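\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{natbib}
\bibpunct[, ]{(}{)}{,}{a}{}{,}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=black]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\mk}{\operatorname{mk}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{Improved Approximations for Permutation Flow Shop Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The permutation flow shop problem (PFSP) is a basic model of a production line.
In it, $n$ jobs pass through $m$ machines in a fixed sequence, and one must choose a single job order that every machine obeys.
For both the makespan and the total weighted completion time, the best published approximation ratio is $O(\sqrt{\min\{m,n\}})$, due to Nagarajan and Sviridenko (Math.\ Oper.\ Res., 2009).
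No comparison with job lengths and machine loads alone can improve this ratio.

We give two randomized algorithms that break the square-root barrier for the makespan.
The first has ratio $\Ot(n^{\beta})$ with $\beta=\frac{3-\sqrt5}{2}<0.382$, and the second has ratio $\Ot(m^{\gamma})$ with $\gamma=\frac{10-\sqrt5}{19}<0.409$.
Building on them, we compute one order that attains the smaller of these ratios simultaneously for the makespan, the total weighted completion time, and every weighted $\ell_q$-norm of the completion times.
The algorithms apply recursively a two-level decomposition of the kind that Zhao and Xiao used for dial-a-ride problems.
\end{abstract}

\section{Introduction}
In the permutation flow shop problem (PFSP), the input consists of a set $J$ of $n$ jobs, machines $1,\dots,m$, and a processing time $p_{ij}\ge 0$ for every machine $i$ and job $j$.
Each job visits the machines from $1$ to $m$, and a machine works on one job at a time, without interruption.
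A solution is an order $\sigma$ of the jobs.
All machines process the jobs in this order, including operations of length zero, and every operation starts as early as possible.
We write $C_j(\sigma)$ for the time at which job $j$ leaves machine $m$.

Two objectives are standard.
The \emph{makespan} is $\max_j C_j(\sigma)$.
Given job weights $w_j>0$, the \emph{total weighted completion time} is $\sum_j w_jC_j(\sigma)$.
We study both, with $m$ and $n$ part of the input, and we compare our solutions with the best permutation schedule.

\subsection{Related Work}
We summarize what is known for the two objectives, and then describe the routing techniques that we borrow.

\textbf{Makespan.}
\citet{johnson} solved the case $m=2$ exactly.
The case $m=3$ is strongly NP-hard \citep{gjs}, and there is an approximation scheme for every fixed $m$ \citep{hall}.
For arbitrary $m$, \citet{gs} obtained the ratio $\lceil m/2\rceil$, and \citet{svir} improved it to $O(\sqrt{m\log m})$.
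\citet{ns} related the PFSP to longest increasing subsequences.
They proved that a random order has ratio $O(\sqrt{\min\{m,n\}})$, and they also gave a deterministic algorithm with this ratio.
Recent accounts still list their result as the state of the art \citep{ass,ghs}.
The first of these accounts also describes a faster $O(\sqrt{m+n})$-approximation based on weighted monotone subsequences.

The analysis of \citet{ns} uses two lower bounds, the longest job and the most loaded machine.
\citet{psw} constructed instances on which every permutation schedule exceeds both bounds by a factor of $\Omega(\sqrt{\min\{m,n\}})$.
A better ratio therefore needs a different lower bound.
The question of whether any polynomial improvement is possible has been open in the literature since 2009.
Flow shops in which different machines may use different orders form a separate problem; see \citet{ms}.

\textbf{Weighted completion time.}
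\citet{ns} obtained the ratio $O(\sqrt{\min\{m,n\}})$ for this objective as well, by rounding a linear program.
They showed that the integrality gap of their program has the same order.

\textbf{Consistent orders in vehicle routing.}
In dial-a-ride problems, a set of requests is ordered once by its pickups and once by its deliveries.
\citet{ghnr} used the theorem of \citet{es} to find many requests on which the two orders agree.
\citet{zx} developed this in two ways.
They split the requests into few monotone subsequences and charged each subsequence once to the optimal tours.
They also introduced a two-level decomposition, which cuts one order into blocks and rearranges each block according to the other order.
These two ideas are our starting point.
Their paper does not treat scheduling.

\subsection{Our Results}
Throughout, let
\[
\beta=\frac{3-\sqrt5}{2}=0.3819\ldots\qquad\text{and}\qquad
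\gamma=\frac{1+\beta}{3+\beta}=\frac{10-\sqrt5}{19}=0.4086\ldots
\]
Our algorithms always meet their guarantees and run in expected polynomial time.

\begin{enumerate}
\item We give two algorithms for the makespan, with ratios $n^{\beta}\log^{O(1)}n$ (Theorem~\ref{thm:n}) and $m^{\gamma}\log^{O(1)}m$ (Theorem~\ref{thm:m}).
Together they give the ratio $\Ot(\min\{m,n\}^{0.409})$, a polynomial improvement over $O(\sqrt{\min\{m,n\}})$ for every relation between $m$ and $n$.

\item We compute a single order that approximates the whole distribution of completion times of every other order (Theorem~\ref{thm:all}).
It attains the smaller of the two ratios for the makespan, for the total weighted completion time, and for $(\sum_j w_jC_j^q)^{1/q}$ for all $q\ge1$ at once.
In particular, it beats the integrality gap of the linear program of \citet{ns}.
\end{enumerate}

Both results rest on one step, which applies to any ordered partition of the jobs into groups.
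The step shows that some jobs can safely be shuffled within their groups, and it sorts the other jobs into much smaller groups.
Sorting increases the optimum only moderately, because an optimal order splits into few subsequences that agree with the new groups.
The output has the same form as the input, so the step can be repeated.
The exponent $\beta$ is the fixed point of this recursion.

\section{Preliminaries}\label{sec:prelim}
Logarithms are to base $2$.
An \emph{interval} is a nonempty set of consecutive machines.
We write $I\preceq I'$ if $\max I\le\min I'$, and we put $p_j(I)=\sum_{i\in I}p_{ij}$.
The \emph{length} of job $j$ is $\sum_i p_{ij}$, and the \emph{load} of machine $i$ is $\sum_j p_{ij}$.
Jobs of length zero can be placed first at no cost, so we assume that there are none.

An \emph{order} is a sequence of distinct jobs, not necessarily all of them.
Let $\mk(\sigma)$ be the makespan when only the jobs of $\sigma$ are processed, and let $\OPT$ be the least makespan of an order of $J$.
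The usual critical-path formula states that
\begin{equation}\label{eq:path}
\mk(\sigma)=\max\sum_{r=1}^{q}p_{j_r}(I_r),
\end{equation}
where the maximum is over all subsequences $j_1,\dots,j_q$ of $\sigma$ and all intervals $I_1\preceq\dots\preceq I_q$.
Hence deleting jobs does not increase the makespan.
Moreover, if $S_1,\dots,S_k$ partition the jobs of $\sigma$, and $\sigma[S]$ denotes the restriction of $\sigma$ to $S$, then
\begin{equation}\label{eq:sub}
\mk(\sigma)\le\sum_{t=1}^{k}\mk(\sigma[S_t]).
\end{equation}
A set $B\subseteq J$ is a \emph{$T$-outlier set} if $J\setminus B$ has an order of makespan at most $T$.

We next discretize \eqref{eq:path}.
After adding empty machines, we may assume that $m$ is a power of two.
The \emph{dyadic intervals of level $k$} are the intervals $\{a2^k+1,\dots,(a+1)2^k\}$ with $a$ an integer.
Fix a number $\tau$ that is at least the length of every job.
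A \emph{layer} is a pair $(k,h)$, where $0\le k\le\log m$ and $h=\tau2^{-e}$ for an integer $0\le e\le\lceil\log(nm)\rceil$.
We call $h$ the \emph{scale} of the layer, and we denote the number of layers by $\Lambda=O(\log^2(2nm))$.

An \emph{atom} of the layer $(k,h)$ is a pair $(j,D)$, where $D$ is a dyadic interval of level $k$ and $h\le p_j(D)<2h$.
Two atoms of a layer are \emph{tied} if they have the same interval and $k\ge1$.
If two atoms of a layer are not tied, then their intervals are comparable under $\preceq$.
Note that atoms of level $0$ are never tied, even when they lie on the same machine.

A \emph{chain} of $\sigma$ is a sequence of atoms $(j_1,D_1),\dots,(j_q,D_q)$ of one layer such that $j_1,\dots,j_q$ is a subsequence of $\sigma$ and $D_1\preceq\dots\preceq D_q$.
Its \emph{value} is $qh$.
A chain contains no two tied atoms.
Let $\chi(\sigma)$ be the largest value of a chain of $\sigma$.

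\begin{lemma}\label{lem:chain}
Every order $\sigma$ satisfies $\chi(\sigma)\le\mk(\sigma)\le4\Lambda\chi(\sigma)+\tau$.
\end{lemma}
\begin{proof}
The first inequality follows from \eqref{eq:path}.
For the second, take jobs and intervals that attain the maximum in \eqref{eq:path}.
Partition each $I_r$ into dyadic intervals, with at most two of each level.
There are at most $nm$ resulting pairs $(j_r,D)$.
A pair that is not an atom has $p_{j_r}(D)<\tau/(nm)$, so all such pairs contribute at most $\tau$.
The pairs that are atoms of a given layer form at most two chains, and each contributes less than $2h$.
Thus each layer contributes at most $4\chi(\sigma)$.
\end{proof}

The next lemma is the standard first-moment bound for increasing subsequences of a random permutation.
Its use for flow shops goes back to \citet{ns}.

\begin{lemma}\label{lem:random}
Let $A$ be a set of atoms of one layer, and let $d\ge1$ be an integer.
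If the layer has level $0$, assume that at most $d$ atoms of $A$ lie on any one machine.
Order the jobs uniformly at random.
For every $\kappa>0$, with probability at least $1-2^{-\kappa}$, every chain contained in $A$ has at most $6\sqrt{|A|}+30d+\kappa$ atoms.
\end{lemma}
\begin{proof}
Let $q=\lceil6\sqrt{|A|}+30d+\kappa\rceil$.
Number the atoms of $A$ by nondecreasing left endpoint.
If $a_1,\dots,a_q$ are the numbers along a chain, then $a_{r+1}>a_r-d$.
Hence the integers $a_r+rd$ increase strictly and lie in $[1,|A|+qd]$.
There are therefore at most $\binom{|A|+qd}{q}$ sequences of $q$ atoms that could form a chain.
Each involves $q$ distinct jobs and is a chain with probability $1/q!$.
The probability that one of them is a chain is at most
\[
\left(\frac{e^2(|A|+qd)}{q^2}\right)^{q}\le\left(\frac{e^2}{36}+\frac{e^2}{30}\right)^q\le2^{-q}\le2^{-\kappa}.\qedhere
\]
\end{proof}

In the proofs, $\Ot(\cdot)$ hides a fixed power of $\log(2nm)$ for the instance on which the layers are defined.
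Each algorithm first makes both dimensions of that instance polynomial in the parameter that appears in its ratio.
We treat powers with irrational exponents as exact; computing them to $O(\log(nm))$ bits changes only constants.

\section{Two Algorithms for the Makespan}\label{sec:two}
This section presents the algorithms \textsc{Alg.1} and \textsc{Alg.2}.
Each receives a target $T$, \emph{rejects} some jobs, and orders the rest.
Its bound on the makespan holds for every admissible $T$, and it rejects at most $4|B|$ jobs for every $T$-outlier set $B$.
In particular, it rejects nothing when $T\ge\OPT$.
Allowing rejections is what makes the recursion possible, and we use it again in Section~\ref{sec:all}.

\subsection{The First Algorithm}
We start with a special case.
Suppose that $\OPT\le T$ and that every job has an operation of length at least $T/\lambda$.
Mark one such operation per job, and sort the jobs by nonincreasing index of the marked machine.
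In an optimal order, a subsequence along which this index never decreases has at most $\lambda$ jobs, by \eqref{eq:path}.
So the optimal order splits into at most $\lambda$ subsequences along which the index decreases strictly.
These are also subsequences of the sorted order, whose makespan is thus at most $\lambda T$ by \eqref{eq:sub}.
This is the accounting that \citet{zx} use to make two tours consistent.

In general, the work of a job may be spread thinly over many machines.
We must then mark an interval instead of a machine, and jobs with the same marked interval remain tied.
Sorting thus determines only the upper level of a two-level decomposition, and we still have to order each block.

A \emph{grouping} $\G$ of a set $V\subseteq J$ is an ordered partition of $V$ into \emph{groups}.
Its \emph{width} is the size of its largest group.
An order \emph{respects} $\G$ if jobs of earlier groups precede jobs of later groups.
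For $B\subseteq V$, the pair $(\G,B)$ is \emph{$T$-feasible} if $V\setminus B$ has an order that respects $\G$ and has makespan at most $T$.
The set $B$ appears only in the analysis.
We always have $T\ge\tau$, and we fix
\[
\eta=\frac{1}{8\log(2n)}\qquad\text{and}\qquad\kappa=\lceil\log(2\Lambda nm^2)\rceil.
\]

Section~\ref{sec:clean} removes obstructions that no order within the groups can avoid.
Section~\ref{sec:refine} shows how to reduce the width, and Section~\ref{sec:rec} repeats the two steps.

\subsubsection{Clean a Grouping}\label{sec:clean}
Consider a chain of an order that respects $\G$.
It is \emph{forced} if, whenever two of its atoms belong to the same group, they have level $0$ and lie on the same machine.
The atoms of a forced chain can be rearranged into a chain of \emph{any} order that respects $\G$ and contains their jobs.
We call $\G$ \emph{$T$-clean} if all its forced chains have value less than $2T$.
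Deleting jobs preserves this property.
A \emph{transversal} is an order that respects $\G$ and has at most one job from each group.

The procedure \textsc{Clean}$(\G,T)$ repeatedly finds a forced chain of value at least $2T$ and rejects its jobs, until no such chain remains.

\begin{lemma}\label{lem:clean}
\textsc{Clean} runs in polynomial time and returns a $T$-clean grouping $\G'$.
Every transversal of $\G'$ has makespan at most $9\Lambda T$.
If $(\G,B)$ is $T$-feasible and $Z$ is the set of rejected jobs, then $|Z|\le2|B\cap Z|$ and $(\G',B\setminus Z)$ is $T$-feasible.
\end{lemma}
\begin{proof}
A forced chain chooses at most one dyadic interval per group.
From that group it takes one atom on this interval, or any number of them if the level is $0$.
A longest forced chain in a layer can therefore be found by dynamic programming over the groups.

Every chain of a transversal is forced.
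By Lemma~\ref{lem:chain}, a transversal of $\G'$ has makespan at most $8\Lambda T+\tau\le9\Lambda T$.

Now let $\sigma^*$ witness that $(\G,B)$ is $T$-feasible.
A rejected chain of scale $h$ has at least $2T/h$ atoms.
Those whose jobs lie outside $B$ can be rearranged into a chain of $\sigma^*$, so there are at most $T/h$ of them.
Thus at least half of each rejected chain lies in $B$.
Finally, deleting $Z$ from $\sigma^*$ shows that $(\G',B\setminus Z)$ is $T$-feasible.
\end{proof}

\subsubsection{Refine a Grouping}\label{sec:refine}
Let $\G$ be a $T$-clean grouping of $V$ with width at most $s$.
We are also given a number $\lambda\ge1$ and an integer $s'\ge1$.
The procedure \textsc{Refine} maintains a set $R\subseteq V$ of remaining jobs, initially equal to $V$.

Fix a layer, a group $G$, and an interval $I$.
Consider the atoms $(j,D)$ of this layer with $j\in G\cap R$ and $D\subseteq I$.
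Let the \emph{packing} $P(G,I)$ be an inclusion-wise maximal set of these atoms that contains at most one atom of each job and at most $s'$ mutually tied atoms.
We compute it by a fixed greedy rule, and we recompute it whenever $R$ changes.

A \emph{route} is a sequence $(G_1,I_1),\dots,(G_q,I_q)$ in which $G_1,\dots,G_q$ are distinct groups listed in the order of $\G$, and $I_1\preceq\dots\preceq I_q$.
It is \emph{heavy} for a layer of scale $h$ if
\begin{equation}\label{eq:heavy}
\sum_{r=1}^{q}|P(G_r,I_r)|\ \ge\ \frac{Ts}{\eta\lambda h}.
\end{equation}
A route that maximizes the left-hand side can be found by dynamic programming.
\textsc{Refine} sorts the jobs of heavy routes and shuffles all the others (Algorithm~\ref{alg:refine}).
Each iteration of its loop removes a job from $R$, so there are at most $|V|$ iterations.

\begin{algorithm}[t]
\caption{\textsc{Refine}$(\G,T,s,\lambda,s')$}\label{alg:refine}
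\small
\begin{algorithmic}[1]
\Require A $T$-clean grouping $\G$ of $V$ with width at most $s$.
\Ensure An order $\sigma_R$ of a set $R\subseteq V$, and a grouping $\G'$ of $V\setminus R$ with width at most $s'$.
\State Set $R:=V$.
\While{some layer has a heavy route $(G_1,I_1),\dots,(G_q,I_q)$}
\State Record each packing $P(G_r,I_r)$ as a \emph{batch} of $G_r$, and remove the jobs of these batches from $R$.
\EndWhile
\State Split each batch into new groups, putting two jobs together exactly when their atoms are tied.
\State\label{line:sort} Form $\G'$ by listing the new groups first by their group in $\G$, then by their batch, and within a batch by nonincreasing left endpoint of their interval.
\State\label{line:shuffle} Form $\sigma_R$ by following $\G$ and ordering each set $G\cap R$ uniformly at random.
\State \Return $\sigma_R$ and $\G'$.
\end{algorithmic}
\end{algorithm}

We first show that the new grouping costs only a factor of $\lambda$, apart from a few additional outliers.

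\begin{lemma}\label{lem:sorted}
If $(\G,B)$ is $T$-feasible, then $(\G',B')$ is $\lambda T$-feasible for some set $B'$ with $|B'|\le|B|+\eta|V|$.
\end{lemma}
\begin{proof}
Let $\sigma^*$ be an order of $V\setminus B$ that respects $\G$ and has makespan at most $T$.

Consider a batch $P$, and ignore its atoms whose jobs lie in $B$.
On the other atoms, write $(j,D)\to(j',D')$ if $j$ precedes $j'$ in $\sigma^*$ and $D\preceq D'$.
This is a strict partial order.
Let $c(P)$ be the largest size of a totally ordered subset.
Label each atom by the largest size of a totally ordered subset that ends at it.
As in the theorem of \citet{mirsky}, the labels partition the atoms into $c(P)$ antichains.

Suppose that $(j,D)$ and $(j',D')$ lie in one antichain and that $j$ precedes $j'$ in $\sigma^*$.
Then $D\not\preceq D'$.
So either the atoms are tied, or $D'$ lies strictly to the left of $D$.
By line~\ref{line:sort}, the group of $j$ in $\G'$ equals or precedes the group of $j'$.
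Thus $\sigma^*$, restricted to any one antichain, respects $\G'$.

We now count the antichains.
Let $P_1,\dots,P_q$ be the batches created from one heavy route of scale $h$.
Since $\sigma^*$ respects $\G$ and $I_1\preceq\dots\preceq I_q$, totally ordered subsets of these batches concatenate to a chain of $\sigma^*$.
Lemma~\ref{lem:chain} and \eqref{eq:heavy} give
\[
\sum_{r=1}^q c(P_r)\le\frac Th\le\frac{\eta\lambda}{s}\sum_{r=1}^q|P_r|.
\]
For a group $G$ of $\G$, let $c(G)$ be the sum of $c(P)$ over its batches.
No job belongs to two batches, so $\sum_G c(G)\le\eta\lambda|V|/s$.
Hence at most $\eta|V|/s$ groups have $c(G)>\lambda$, and these groups contain at most $\eta|V|$ jobs.
Let $B'$ consist of the jobs of $V\setminus R$ that lie in $B$ or in one of these groups.

Order $(V\setminus R)\setminus B'$ according to $\G'$, and use $\sigma^*$ within each group of $\G'$.
Call this order $\sigma'$.
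In every group $G$ with $c(G)\le\lambda$, number the antichains from $1$ to $c(G)$.
Let $S_t$ consist of the jobs in the $t$-th antichains of all these groups.
The orders $\sigma'$ and $\sigma^*$ agree on each antichain, and both respect $\G$.
Therefore $\sigma'[S_t]=\sigma^*[S_t]$.
There are at most $\lambda$ sets $S_t$, so \eqref{eq:sub} yields $\mk(\sigma')\le\lambda T$.
\end{proof}

Next we show that the absence of heavy routes makes the shuffled order short.
This does not require $\G$ to be feasible.

\begin{lemma}\label{lem:shuffled}
Suppose that every transversal of $\G$ has makespan at most $\Delta$.
With probability at least $1/2$,
\begin{equation}\label{eq:chiR}
\chi(\sigma_R)\le\frac{Ts}{\eta\lambda s'}+6\sqrt{\frac{\Delta Ts}{\eta\lambda}}+(60+2\kappa)T.
\end{equation}
\end{lemma}
\begin{proof}
All packings below refer to the final set $R$, which does not depend on the random choices.
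Fix a layer of scale $h$, a group $G$, and an interval $I$.
Call an atom $(j,D)$ of the layer \emph{local} if $j\in G\cap R$ and $D\subseteq I$, and suppose that there is such an atom.
Define three numbers:
\begin{itemize}
\item $x=|P(G,I)|$;
\item $b$ is the largest number of local atoms of one job;
\item $d$ is the largest number of local atoms on one machine if the level is $0$, and $d=1$ otherwise.
\end{itemize}
Let $A$ be the set of local atoms whose jobs occur in $P(G,I)$.
Then $|A|\le xb$.
Since the packing is maximal, every local atom outside $A$ is tied with $s'$ atoms of the packing.
The local atoms outside $A$ thus lie on at most $x/s'$ intervals, each with at least two machines.
A chain uses each such interval at most once.
Applying Lemma~\ref{lem:random} to $A$, we find that with probability at least $1-2^{-\kappa}$ every chain of local atoms has at most
\begin{equation}\label{eq:local}
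x/s'+6\sqrt{xb}+30d+\kappa
\end{equation}
atoms.
There are at most $\Lambda nm^2$ choices of the layer, $G$, and $I$.
With probability at least $1/2$, the bound \eqref{eq:local} holds for all of them, and we assume that it does.

Take a chain of $\sigma_R$ with scale $h$.
Let $G_1,\dots,G_q$ be the groups that it meets, and let $I_r$ be the smallest interval that covers its atoms in $G_r$.
These pairs form a route.
Write $x_r,b_r,d_r$ for the three numbers of $(G_r,I_r)$.
We claim that
\[
h\sum_r x_r<\frac{Ts}{\eta\lambda},\qquad
h\sum_r b_r\le\Delta,\qquad
hq\le h\sum_r d_r<2T.
\]
The first inequality holds because the route is not heavy.
For the second, choose a job $j_r\in G_r\cap R$ with $b_r$ local atoms.
Their intervals are disjoint, so $p_{j_r}(I_r)\ge hb_r$.
The chosen jobs form a transversal, and \eqref{eq:path} applies.
For the third, choose $d_r$ local atoms of $G_r$ on a common interval, for each $r$.
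Together they form a forced chain, and $\G$ is $T$-clean.

Now sum \eqref{eq:local} over $r$ and multiply by $h$.
By the Cauchy--Schwarz inequality, $h\sum_r\sqrt{x_rb_r}\le(h\sum_rx_r)^{1/2}(h\sum_rb_r)^{1/2}$.
The claimed inequalities then give \eqref{eq:chiR}.
\end{proof}

The value $\chi(\sigma_R)$ can be computed by dynamic programming, and each call of \textsc{Refine} will come with a known value of $\Delta$.
We repeat line~\ref{line:shuffle} until \eqref{eq:chiR} holds, which takes at most two trials in expectation.
By Lemma~\ref{lem:chain}, we then have
\begin{equation}\label{eq:mkR}
\mk(\sigma_R)=\Ot\left(T+\frac{Ts}{\lambda s'}+\sqrt{\frac{\Delta Ts}{\lambda}}\right).
\end{equation}

\subsubsection{The Order of the Jobs}\label{sec:rec}
We first explain the choice of parameters, ignoring logarithms.
By Lemma~\ref{lem:clean}, we may take $\Delta\approx T$.
To make \eqref{eq:mkR} equal to $FT$, we choose $\lambda=s/F^2$ and $s'=F$.
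If groupings of width $F$ can be ordered with a loss of $F^{a}$, then the sorted jobs cost $\lambda F^aT$.
The two costs balance at $F=s^{1/(3-a)}$.
Starting from $a=\frac12$, this gives the exponents $\frac25,\frac5{13},\frac{13}{34},\dots$, which converge to the smaller root $\beta$ of
\begin{equation}\label{eq:beta}
\beta^2-3\beta+1=0.
\end{equation}
The procedure \textsc{Descend} (Algorithm~\ref{alg:descend}) uses $F=s^\beta$ in every round.

\begin{algorithm}[t]
\caption{\textsc{Descend}$(\G,T,s)$}\label{alg:descend}
\small
\begin{algorithmic}[1]
\Require A grouping $\G$ of $V$ with width at most $s$, where $1\le s\le n$, and a number $T\ge\tau$.
\Ensure An order $\sigma$ of the jobs of $V$ that are not rejected.
\State Let $\sigma$ be empty, and set $\G:=\textsc{Clean}(\G,T)$.
\While{$s\ge2$}
\State Set $(\sigma_R,\G):=\textsc{Refine}(\G,T,s,s^{1-2\beta},\lfloor s^\beta\rfloor)$, using $\Delta=9\Lambda T$, and append $\sigma_R$ to $\sigma$.
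\State Set $T:=s^{1-2\beta}T$, then $s:=s^\beta$, and then $\G:=\textsc{Clean}(\G,T)$.
\EndWhile
\State Append the jobs of $\G$, whose groups are now singletons, to $\sigma$ in the order of $\G$.
\State \Return $\sigma$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:descend}
\textsc{Descend}$(\G,T,s)$ returns an order of makespan $\Ot(s^\beta T)$.
If $(\G,B)$ is $T$-feasible, it rejects at most $2|B|+|V|/4$ jobs.
\end{lemma}
\begin{proof}
Let $s_i$ and $T_i$ be the values of $s$ and $T$ after $i$ rounds, and let $k$ be the number of rounds.
Since $s_i=s^{\beta^i}$ and $\beta<1/2$, we have $k\le\log(2n)$.
By \eqref{eq:beta},
\[
s_{i+1}^\beta T_{i+1}=s_i^{\beta^2+1-2\beta}T_i=s_i^\beta T_i,
\]
so $s_i^\beta T_i=s^\beta T$ for all $i$.

The call of \textsc{Refine} with width bound $s_i$ has $s_i/\lambda=s_i^{2\beta}$ and $s'\ge s_i^\beta/2$.
By \eqref{eq:mkR}, it produces an order of makespan $\Ot(s_i^\beta T_i)=\Ot(s^\beta T)$.
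The last part of $\sigma$ is a transversal of a $T_k$-clean grouping.
Its makespan is at most $9\Lambda T_k\le9\Lambda s^\beta T$.
The first claim follows from \eqref{eq:sub}.

For the second claim, let $Z_i$ be the set rejected by the call of \textsc{Clean} with bound $T_i$.
Lemmas~\ref{lem:clean} and~\ref{lem:sorted} give sets $B_0=B,B_1,\dots,B_k$ such that the input of this call is $T_i$-feasible with $B_i$.
These sets satisfy
\[
|Z_i|\le2|B_i\cap Z_i|\qquad\text{and}\qquad|B_{i+1}|\le|B_i|-|B_i\cap Z_i|+\eta|V|.
\]
Summing gives $\sum_{i=0}^{k}|Z_i|\le2(|B|+k\eta|V|)\le2|B|+|V|/4$.
\end{proof}

The term proportional to $|V|$ disappears if we give the rejected jobs further chances.

\begin{lemma}\label{lem:repeat}
Let $B\subseteq J$.
Suppose that a procedure, given any $V\subseteq J$, rejects at most $2|B|+|V|/2$ jobs and orders the others with makespan at most $H$.
Run it $\lfloor\log n\rfloor+1$ times, first on $J$ and afterwards on the jobs rejected by the previous run, and concatenate the orders.
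The result has makespan $O(H\log(2n))$ and omits at most $4|B|$ jobs.
\end{lemma}
\begin{proof}
By induction, run $r$ rejects at most $4|B|+n2^{-r}$ jobs.
For the last run, $n2^{-r}<1$.
The bound on the makespan follows from \eqref{eq:sub}.
\end{proof}

It remains to remove the dependence of the logarithms on $m$.

\begin{lemma}\label{lem:merge}
If every job has length at most $T$, we can merge consecutive machines so that at most $2n^2+1$ machines remain and the makespan of every order increases by an amount in $[0,2T]$.
\end{lemma}
\begin{proof}
Partition the machines greedily into consecutive blocks so that each block is a single machine or has total load at most $T/n$, and any two consecutive blocks have total load more than $T/n$.
The total load is at most $nT$, so there are at most $2n^2+1$ blocks.
Replace each block by one machine, adding up the processing times.

Extending the intervals in \eqref{eq:path} to whole blocks shows that the makespan does not decrease.
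Conversely, take jobs and intervals of blocks that attain the new makespan.
From each interval, delete its first and its last block, unless that block is a single machine.
This loses at most $2T/n$ per job.
The nonempty intervals that remain are ordered by $\preceq$ in the original instance, so their total is at most the original makespan.
\end{proof}

We can now define \textsc{Alg.1}, given $T$ and jobs of length at most $T$.
It merges machines by Lemma~\ref{lem:merge} and sets $\tau=T$.
It then applies Lemma~\ref{lem:repeat} to the following procedure: given $V$, call \textsc{Descend}$(\G,3T,n)$, where $\G$ has the single group $V$.

\begin{theorem}\label{thm:n}
If every job has length at most $T$, then \textsc{Alg.1} returns an order of makespan at most $Tn^\beta\log^{O(1)}n$ that omits at most $4|B|$ jobs, for every $T$-outlier set $B$.
Consequently, the makespan can be approximated within $n^\beta\log^{O(1)}n$.
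\end{theorem}
\begin{proof}
In the merged instance, $(\G,B\cap V)$ is $3T$-feasible for every $V$, and there are $O(n^2)$ machines.
Lemmas~\ref{lem:descend} and~\ref{lem:repeat} give the stated bounds for this instance.
The makespan in the original instance is no larger.

For the approximation algorithm, let $T$ start at the largest job length or machine load, whichever is greater, and double it until no job is rejected.
The empty set is a $T$-outlier set when $T\ge\OPT$, so we stop with $T\le2\cdot\OPT$.
\end{proof}

\subsection{The Second Algorithm}
When $n$ is much larger than $m$, most jobs are short compared with the optimum.
\textsc{Alg.2} exploits this in its first refinement.
At that point there is only one group, so $\Delta$ is merely the length of one job.

Assume that every job has length at most $T$ and every machine has load at most $2T$.
The total processing time is then at most $2mT$.
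Put
\[
F=m^\gamma\qquad\text{and}\qquad\lambda=m/F^2.
\]
We have $1\le\lambda\le m$.
The identity $\gamma(3+\beta)=1+\beta$ is equivalent to
\begin{equation}\label{eq:gamma}
\lambda\,(m/F)^\beta=F.
\end{equation}
A job is \emph{short} if its length is less than $T/\lambda$, and \emph{long} otherwise.
We order the two kinds separately and concatenate the results.

\textbf{Short jobs.}
Pack the short jobs greedily into bundles of total length less than $2T/\lambda$, so that all bundles but one have total length at least $T/\lambda$.
There are at most $2m\lambda+1$ bundles.
Treat each bundle as one job by adding up its processing times.
Order the bundles uniformly at random, and then replace each bundle by its jobs.

\begin{lemma}\label{lem:short}
In expected polynomial time we can order all short jobs with makespan at most $FT\log^{O(1)}m$.
\end{lemma}
\begin{proof}
By \eqref{eq:path}, replacing a bundle by its jobs does not increase the makespan.
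Define the layers on the instance of bundles, which has $O(m^2)$ jobs, with $\tau=2T/\lambda$.
The atoms of one bundle in one layer have disjoint intervals.
Hence a layer of scale $h$ has at most $2mT/h$ atoms.
At level $0$, at most $2T/h$ of them lie on one machine.
By Lemma~\ref{lem:random} and a union bound over the layers, with probability at least $1/2$ every chain has value at most
\[
6\sqrt{2mTh}+60T+\kappa h\le12FT+(60+2\kappa)T,
\]
where we used $h\le2T/\lambda$.
We repeat until this bound holds, and apply Lemma~\ref{lem:chain}.
\end{proof}

\textbf{Long jobs.}
There are at most $2m\lambda\le2m^2$ long jobs.
From now on they alone form the instance, so $n\le2m^2$, and we set $\tau=T$.
For each $\ell\in\{T,T/2,T/4,\dots\}$ with $\ell\ge T/\lambda$, let $J_\ell$ contain the long jobs whose length lies in $(\ell/2,\ell]$.
These $O(\log(2m))$ classes partition the long jobs.
For the class $J_\ell$, put
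\[
s=\frac{4mT}{\ell}\qquad\text{and}\qquad s'=\left\lceil\frac{s}{\lambda F}\right\rceil.
\]
Then $|J_\ell|\le s\le4m\lambda$ and $s'\le5m/F$.
Algorithm~\ref{alg:long} processes a subset of this class.

\begin{algorithm}[t]
\caption{One run on a class of long jobs}\label{alg:long}
\small
\begin{algorithmic}[1]
\Require A set $V\subseteq J_\ell$.
\Ensure An order of the jobs of $V$ that are not rejected.
\State Let $\G$ have the single group $V$, and set $\G:=\textsc{Clean}(\G,T)$.
\State Set $(\sigma_R,\G'):=\textsc{Refine}(\G,T,s,\lambda,s')$, using $\Delta=\ell$.
\State \Return $\sigma_R$ followed by $\textsc{Descend}(\G',\lambda T,\min\{s',n\})$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:long}
Algorithm~\ref{alg:long} returns an order of makespan $\Ot(FT)$.
For every $T$-outlier set $B$, it rejects at most $2|B\cap V|+|V|/2$ jobs.
\end{lemma}
\begin{proof}
A transversal of $\G$ has at most one job, so $\Delta=\ell$ is valid.
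We have $s/(\lambda s')\le F$ and $\sqrt{\ell Ts/\lambda}=2FT$.
Thus $\mk(\sigma_R)=\Ot(FT)$ by \eqref{eq:mkR}.
By Lemma~\ref{lem:descend} and \eqref{eq:gamma}, the second part has makespan $\Ot((m/F)^\beta\lambda T)=\Ot(FT)$.

Initially, $(\G,B\cap V)$ is $T$-feasible.
Suppose that the first line rejects $z$ jobs.
By Lemmas~\ref{lem:clean} and~\ref{lem:sorted}, $(\G',B')$ is $\lambda T$-feasible for a set $B'$ with $|B'|\le|B\cap V|-z/2+\eta|V|$.
By Lemma~\ref{lem:descend} and $\eta\le1/8$, the total number of rejected jobs is at most $z+2|B'|+|V|/4\le2|B\cap V|+|V|/2$.
\end{proof}

\textsc{Alg.2} orders the short jobs by Lemma~\ref{lem:short}.
It then applies Lemma~\ref{lem:repeat} to Algorithm~\ref{alg:long} on each class $J_\ell$, and it concatenates all the orders.
The class $J_\ell$ loses at most $4|B\cap J_\ell|$ jobs.
Using \eqref{eq:sub} and the doubling search from the proof of Theorem~\ref{thm:n}, we obtain the following result.

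\begin{theorem}\label{thm:m}
If every job has length at most $T$ and every machine has load at most $2T$, then \textsc{Alg.2} returns an order of makespan at most $Tm^\gamma\log^{O(1)}m$ that omits at most $4|B|$ jobs, for every $T$-outlier set $B$.
Consequently, the makespan can be approximated within $m^\gamma\log^{O(1)}m$.
\end{theorem}

Since $\beta<\gamma$, running \textsc{Alg.1} when $n\le m$ and \textsc{Alg.2} otherwise gives the ratio $\Ot(\min\{m,n\}^\gamma)$.
This is consistent with the instances of \citet{psw}, because Lemma~\ref{lem:sorted} compares our order with the best permutation schedule itself.

\section{An Improved Approximation Algorithm for Weighted Completion Times}\label{sec:all}
We now use the ability of \textsc{Alg.1} and \textsc{Alg.2} to tolerate outliers.
Write $w(S)=\sum_{j\in S}w_j$, and let $W(T)$ be the least weight of a $T$-outlier set.
For a sufficiently large absolute constant $c$, put
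\[
\rho=c\cdot\min\{n^\beta\log^c(2n),\ m^\gamma\log^c(2m)\}.
\]

\begin{lemma}\label{lem:weighted}
Given $T>0$, we can compute in expected polynomial time an order of makespan at most $\rho T$ whose omitted jobs have total weight at most $22\,W(T)$.
\end{lemma}
\begin{proof}
Let $B$ be a $T$-outlier set of weight $W(T)$.
We proceed in three steps.

\textbf{Step 1: Bound the lengths and loads.}
Minimize $\sum_jw_jz_j$ over $z\in[0,1]^J$, subject to $\sum_jp_{ij}(1-z_j)\le T$ for every machine $i$, and $z_j=1$ for every job longer than $T$.
The indicator vector of $B$ is feasible.
Reject all jobs with $z_j\ge1/2$ in an optimal solution; they weigh at most $2W(T)$.
The remaining jobs have length at most $T$, and the remaining loads are at most $2T$.

If the first term defines $\rho$, we will use \textsc{Alg.1}, and we put $\nu=n$.
Otherwise we will use \textsc{Alg.2}.
In that case we first order all short jobs by Lemma~\ref{lem:short}, and we put $\nu=2m^2$.
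In both cases at most $\nu$ jobs are left.

\textbf{Step 2: Split by weight.}
Suppose that we are given a number $W>0$.
Reject the jobs left that have weight at most $W/\nu$; together they weigh at most $W$.
Put the jobs of weight more than $W$ into one class.
Split the others into $O(\log(2\nu))$ classes, in each of which the weights differ by a factor of at most $2$.
Run the chosen algorithm with target $T$ on each class, and concatenate the orders.
By Theorems~\ref{thm:n} and~\ref{thm:m} and \eqref{eq:sub}, the makespan is at most $\rho T$ for every $W$.

Now assume that $W\ge W(T)$.
The first class is disjoint from $B$, so it loses no job.
Any other class $S$ loses at most $4|B\cap S|$ jobs, which weigh at most $8w(B\cap S)$.
The total rejected weight is thus at most $2W+W+8W=11W$.

\textbf{Step 3: Search for $W$.}
Let $w_{\min}$ be the smallest weight.
Try all values $W=2^ew_{\min}/12$ with integer $e\ge0$ and $W\le2w(J)$, and keep the outcome with the least rejected weight.
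If $W(T)>0$, then $W(T)\ge w_{\min}$, and one of these values lies in $[W(T),2W(T))$.
If $W(T)=0$, then the first value rejects weight less than $w_{\min}$, and so it rejects nothing.
\end{proof}

We combine these orders by geometric doubling, a standard technique for min-sum objectives \citep{hssw}.
Let $T_0$ be the smallest job length.
For $T=T_0,2T_0,4T_0,\dots$, compute the order of Lemma~\ref{lem:weighted}, and append its jobs to $\sigma$, skipping those that already occur in $\sigma$.
Stop after the first value of $T$ that is at least the total processing time.
For that value $W(T)=0$, so $\sigma$ contains every job.
The number of phases is polynomial in the input size.

\begin{theorem}\label{thm:all}
The order $\sigma$ is computed in expected polynomial time.
For every order $\sigma^*$ of $J$ and every $t\ge0$, it satisfies
\[
w(\{j:C_j(\sigma)>4\rho t\})\le22\,w(\{j:C_j(\sigma^*)>t\}).
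\]
\end{theorem}
\begin{proof}
By \eqref{eq:sub}, every job appended up to and including phase $T$ completes by time $\rho(T+T/2+\cdots)\le2\rho T$.
If $t<T_0$, the set on the right is $J$.
If $t$ exceeds the last value of $T$, the set on the left is empty.
In the remaining case, choose a phase with $t\le T<2t$.
Every job with $C_j(\sigma)>4\rho t$ was omitted in this phase, so these jobs weigh at most $22\,W(T)$.
The jobs with $C_j(\sigma^*)\le t$ form a prefix of $\sigma^*$ with makespan at most $T$.
The other jobs therefore form a $T$-outlier set, and their weight is at least $W(T)$.
\end{proof}

\begin{corollary}
The order $\sigma$ is simultaneously an $88\rho$-approximation for the makespan, for the total weighted completion time, and for $(\sum_jw_jC_j^q)^{1/q}$ for every $q\ge1$.
\end{corollary}
\begin{proof}
For the makespan, let $\sigma^*$ be optimal and take $t=\OPT$ in Theorem~\ref{thm:all}.
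For $q\ge1$ and any order $\sigma^*$ of $J$,
\[
\sum_jw_jC_j(\sigma)^q
=(4\rho)^q\int_0^\infty qt^{q-1}\,w(\{j:C_j(\sigma)>4\rho t\})\,dt
\le22\,(4\rho)^q\sum_jw_jC_j(\sigma^*)^q.
\]
Taking $q$-th roots proves the claim, and $q=1$ is the total weighted completion time.
\end{proof}

\section{Conclusion}
We have shown that the square root is not the limit of approximability for permutation flow shops, for either the makespan or the total weighted completion time.
The ratio $\Ot(\min\{n^{0.382},m^{0.409}\})$ follows from a recursive two-level decomposition, whose cost is bounded by splitting an optimal order into monotone subsequences.
We do not claim that either exponent is optimal.
Natural next questions are whether $\gamma$ can be lowered to $\beta$, whether the algorithms can be derandomized, and whether the exponent $1/3$ can be reached.
Our recursion would give $1/3$ if the refined groups could be ordered without further loss.

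\end{document}
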